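# Dynamic Programming for Disjoint Paths on Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Disjoint Paths on surface-embedded graphs with an unrestricted number of terminal pairs. Standard dynamic programming takes $2^{O(w\log w)}\cdot n$ steps on $n$-vertex graphs of treewidth $w$, and hence $2^{O(\sqrt n\log n)}$ steps on a fixed surface. For many connectivity problems, the non-crossing structure of partial solutions removes both logarithms. We prove that for Disjoint Paths the first logarithm cannot be removed, even in the plane, unless $\mathsf{FPT}=\mathsf{W}[1]$. This answers a question of Baste and Sau. We then improve the second bound to $2^{O(\sqrt{n\log n})}$, on every surface and in every proper minor-closed class. Finally, we reduce 3-SAT with $N$ clauses to planar instances with $O(N^2/\log N)$ vertices, so any asymptotic improvement of this exponent gives a $2^{o(N)}$ algorithm for 3-SAT.

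## 1 Introduction

Given a graph and pairs of terminals $(s_1,t_1),\dots,(s_k,t_k)$, the Disjoint Paths problem asks for pairwise vertex-disjoint paths linking each $s_i$ to $t_i$. It is NP-complete on planar graphs [15]. Much recent work concerns instances with few pairs [3, 5, 14, 17]. When the pairs are many, as in wire routing, the main tool is dynamic programming over a tree-like decomposition.

Scheffler's algorithm [19] takes $2^{O(w\log w)}\cdot n$ steps on graphs of treewidth $w$. On a fixed surface this gives $2^{O(\sqrt n\log n)}$ steps, which to our knowledge is the best previous bound in terms of $n$. In this paper we ask how much an embedding can improve these two bounds.

**Dynamic programming on surfaces.** Dorn, Penninkx, Bodlaender, and Fomin [9] obtained single-exponential algorithms on planar graphs by placing each separator on a closed curve, which disjoint partial solutions must meet in a non-crossing pattern. Rué, Sau, and Thilikos [18] extended this principle to arbitrary surfaces and to partial solutions made of arbitrary connected pieces. On a fixed surface, a separator of size $w$ in their *surface cut decompositions* admits only $2^{O(w)}$ connectivity patterns. Algebraic methods later gave single-exponential algorithms for many of these problems in all graphs [2, 6].

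Disjoint Paths escapes these methods, because a table entry must also say which pair each crossing path serves. Lokshtanov, Marx, and Saurabh [13] showed that Scheffler's bound is optimal in general graphs under the Exponential Time Hypothesis (ETH). Baste and Sau [1] proved the same in planar graphs for a variant with colored vertices. For planar Disjoint Paths itself they excluded time $2^{o(w)}\cdot n^{O(1)}$ under ETH, and left open whether a single-exponential algorithm exists.

**Our results.** We prove three statements.

1. Planar Disjoint Paths has no $2^{o(w\log w)}\cdot n^{O(1)}$ algorithm, even if $w$ is the pathwidth, unless $\mathsf{FPT}=\mathsf{W}[1]$.
2. On graphs of Euler genus $\gamma$, the problem can be solved in $2^{O(\sqrt{(\gamma+1)n\log n})}$ steps. In any proper minor-closed class, $2^{O(\sqrt{n\log n})}$ steps suffice. The algorithm also handles digraphs and minimizes the total length.
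3. A $2^{o(\sqrt{n\log n})}$ algorithm for planar graphs would solve 3-SAT with $N$ clauses in $2^{o(N)}$ steps.

Kumabe [11] reports that two recent manuscripts claim to refute ETH. We therefore state our lower bounds as reductions. The first result does not assume ETH.

**Our techniques.** The lower bounds use the non-crossing principle, which also underlies [9, 18], as a storage mechanism. Since paths cannot cross, their order along one separating curve determines their order along the next. An order of $b$ paths carries $\Theta(b\log b)$ bits, and we show how to read any of these bits without disturbing the others. To do so, we end a path at a terminal and start a new one beside it. A short curve from this terminal to the boundary then limits the number of paths that can pass on that side. Permutations were also the source of hardness in [13], and Włodarczyk and Zehavi [21] encoded information in the way planar paths pass around terminals, for kernelization lower bounds.

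The algorithm resembles that of [18] in choosing separators on which a solution has few possible traces. Here the separator depends on the solution. It runs along stretches of the paths, so that only $O(\sqrt{n/\log n})$ crossings need to be named. Grouping vertices into small clusters is familiar from $r$-divisions [10], and charging a separator for the information it carries is familiar from geometric algorithms [4].

**Organization of the paper.** Section 2 fixes notation and Section 3 states the theorems. In Section 4 we turn programs that manipulate ordered lists into planar instances, and in Section 5 we use such lists to store bits. Sections 6 and 7 contain the two reductions, and Section 8 the algorithm. Section 9 lists open problems.

## 2 Preliminaries

**Graphs.** For a digraph, the terms degree, minor, connectivity, and genus refer to the underlying simple graph. Logarithms are binary. The *primal graph* of a CNF formula has the variables as vertices, two being adjacent if they occur in a common clause.

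**Graphs embedded in surfaces.** A *layered plane graph* is drawn without crossings so that its vertices lie on a sequence of vertical lines and every edge is a straight segment between consecutive lines. The vertices on one line form a *column*. Thus each of these lines meets the drawing only at vertices, as a noose does. We use the following form of the non-crossing principle, which is a consequence of the Jordan curve theorem.

**Observation 2.1.** *Let $Z_1,\dots,Z_p$ be disjoint arcs crossing a rectangle from its left side to its right side. They meet the two sides in the same top-to-bottom order and divide the rectangle into $p+1$ regions. A connected set that avoids them lies in one region. A curve from a point above $Z_i$ to a point below $Z_i$ meets $Z_i$.*

**Tree-like decompositions of graphs.** Treewidth is at most pathwidth, and branchwidth is at most treewidth plus one. In a layered graph, the unions of two consecutive columns form a path decomposition. We need three known facts.

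- **(F1)** A vertex-weighted graph of treewidth $w$ has a set of at most $w+1$ vertices whose removal leaves components of at most half the total weight.
- **(F2)** In a fixed proper minor-closed class, $n$-vertex graphs have $O(n)$ edges [16], and graphs with no $r\times r$ grid minor have treewidth $O(r)$ [7].
- **(F3)** A simple $n$-vertex graph of Euler genus at most $\gamma$ has at most $3n+3\gamma$ edges, and at most $2n+2\gamma$ if it is bipartite. Its treewidth is $O(\sqrt{(\gamma+1)n})$ [8].

## 3 Disjoint paths with many terminals

A *solution* of an instance is a family of pairwise vertex-disjoint paths linking its terminal pairs. We allow $s_i=t_i$. In the *min-sum* version, the edges or arcs have non-negative lengths and we seek a solution of minimum total length.

We call an instance *monotone* if its graph is a layered plane graph of maximum degree at most four and, whenever it has a solution, it has one in which every path moves one column to the right at each step.

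**Theorem 3.1.** *Given a CNF formula $\varphi$ and a path decomposition of its primal graph with bags of size at most $\nu\ge2$, one can construct in polynomial time a monotone instance that is solvable if and only if $\varphi$ is satisfiable, and whose columns have $O(\nu/\log\nu)$ vertices.*

**Theorem 3.2.** *Given a 3-CNF formula $\varphi$ with $N\ge2$ clauses, one can construct in polynomial time a monotone instance with $O(N^2/\log N)$ vertices that is solvable if and only if $\varphi$ is satisfiable.*

**Theorem 3.3.** *Min-sum Disjoint Paths on $n$-vertex graphs or digraphs can be solved deterministically*

1. *in $2^{O(\sqrt{n\log n})}$ steps and polynomial space, in any fixed proper minor-closed class;*
2. *in $2^{O(\sqrt{(\gamma+1)n\log n})}$ steps, if the Euler genus is at most $\gamma$.*

Here an arithmetic operation on lengths counts as one step. The two reductions have the following consequences.

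**Corollary 3.4.** *If Disjoint Paths can be solved in $2^{o(w\log w)}\cdot n^{O(1)}$ steps on planar graphs given with a path decomposition of width $w$, then $\kappa$-Clique can be solved in $f(\kappa)\cdot n^{O(1)}$ steps for some function $f$.*

**Proof.** By Theorem 3.1, satisfiability of a CNF formula $\varphi$ with $\nu$ variables could be decided in $2^{o(\nu)}\cdot|\varphi|^{O(1)}$ steps, using a single bag.

We apply the standard encoding of Clique. Represent each of the $\kappa$ sought vertices of an $n$-vertex graph by $\lceil\log n\rceil$ variables. For every two positions and every two codes that do not name adjacent vertices, add a clause forbidding that combination. The formula has polynomial size and $\nu=\kappa\lceil\log n\rceil$. Once $n$ exceeds a bound depending on $\kappa$, the factor $2^{o(\nu)}$ is at most $n$. Smaller graphs are handled by brute force. ∎

As usual, $f$ is computable if the $o(\cdot)$ bound is effective. The proof also shows that such an algorithm would solve SAT in $2^{o(\nu)}\cdot|\varphi|^{O(1)}$ steps when $\nu$ bounds only the width of a given path decomposition of the primal graph. This is the parameterization studied by Lampis [12].

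**Corollary 3.5.** *If planar Disjoint Paths can be solved in $2^{o(\sqrt{n\log n})}$ steps, then 3-SAT with $N$ clauses can be solved in $2^{o(N)}$ steps.*

**Proof.** In Theorem 3.2 we have $n\log n=O(N^2)$. ∎

Since our instances are monotone, both corollaries also hold for planar acyclic digraphs, by orienting the edges to the right. They hold as well when every path is required to be a shortest path between its terminals.

## 4 List programs

A *list* is a sequence of distinct *tokens*, written from top to bottom. We manipulate lists with four instructions, none of which changes the relative order of the surviving tokens.

- $\mathsf{new}(c)$ inserts a token $c$ at an arbitrary position.
- $\mathsf{drop}(c)$ deletes $c$.
- $\mathsf{copy}(c,c')$ inserts $c'$ next to $c$, on either side.
- $\mathsf{check}(c;\alpha_0,\alpha_1)$ requires at most $\alpha_0$ tokens above $c$ and at most $\alpha_1$ below it.

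If the list has length $p$, we use a check only with $\alpha_0,\alpha_1\le p$ and $\alpha_0+\alpha_1\ge p-1$.

**Definition 4.1.** A *program* on $B$ lists is a sequence of steps that starts and ends with all lists empty. There are two kinds of steps.

- A *local step* applies one instruction to each list.
- A *global step* $\mathsf{check}(c_1,c_2;\alpha_0,\alpha_1,\alpha_2)$ refers to the concatenation of the lists, of length $p$. Here $c_1$ belongs to an earlier list than $c_2$, and $\alpha_0+\alpha_1+\alpha_2=p-1$. The step requires at most $\alpha_0$ tokens above $c_1$, at most $\alpha_1$ between $c_1$ and $c_2$, and at most $\alpha_2$ below $c_2$.

A *run* is an execution that meets all requirements. It is *regular* if every copy is inserted directly below its original.

The set of tokens in each list at each moment depends only on the program. A run chooses their order.

**Stages.** Consider an instruction, or a global step, that changes the length of its list from $p$ to $p'$. We represent it by a layered plane graph called a *stage*.

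The *middle column* of the stage contains one *cluster* of consecutive terminals, or two clusters for a global step. From top to bottom, a cluster consists of:

- a source for $c$, in the case of $\mathsf{new}(c)$;
- a sink for $c$, in the case of $\mathsf{drop}(c)$;
- a sink for $c$, a source for $c$, and a source for $c'$, in the case of $\mathsf{copy}(c,c')$;
- a sink and a source for the checked token, in the case of a check.

The other vertices of the middle column form *segments* above, between, and below the clusters. For a check, the segments have $\alpha_0,\alpha_1$ vertices, or $\alpha_0,\alpha_1,\alpha_2$ vertices if it is global. For the other instructions, both segments have $p$ vertices.

Let $h$ be the size of the middle column, so that $h\ge\max\{p,p'\}$. Choose $D\ge\max\{1,h-\min\{p,p'\}\}$. The stage has vertices $(r,j)$ for $1\le r\le h$ and $-D\le j\le D$, with row $1$ on top and column $0$ as the middle column. For $j\ne0$, we join $(r,j)$ to $(r,j')$ and, if $r<h$, to $(r+1,j')$, where $j'$ is the neighbor of $j$ closer to $0$. Finally, we keep only the top $p$ vertices of column $-D$ and the top $p'$ vertices of column $D$. These are the left and right *ports*.

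**The instance of a program.** Let $\Pi$ be a program whose lists never have more than $\ell$ tokens. For a local step, we stack the $B$ stages vertically with no edges between them. Each has $h\le2\ell+3$, and we use $D=2\ell+3$ for all of them. For a global step we use one stage. It has $h=p+3$, and we take $D=3$.

We identify the right ports of each step with the left ports of the next, in order, and call the resulting column a *cut*. Each source for a token is paired with the next sink for that token. This defines an instance $I(\Pi)$, whose graph is a layered plane graph of maximum degree at most four.

**Observation 4.2.** *Every column of $I(\Pi)$ has $O(B\ell)$ vertices. A local step contributes $O(B\ell^2)$ vertices, and a global step contributes $O(B\ell)$.*

**Lemma 4.3.** *If $I(\Pi)$ has a solution, then $\Pi$ has a run. If $\Pi$ has a regular run, then $I(\Pi)$ has a solution whose paths move one column to the right at each step.*

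**Proof.** Fix a solution. For each token present at a cut, exactly one terminal pair has its source to the left of the cut and its sink to the right. The cut is a separator with exactly one vertex per token. Hence each of these paths uses exactly one vertex of the cut, and no other path meets it. Reading the cut from top to bottom therefore orders the tokens. Moreover, the cuts divide each path into subpaths, each lying in a single stage.

We show by induction that these orders form a run. Draw a stage in a rectangle with its ports on the vertical sides. Every token not named by the instruction gives a *through path* from the left side to the right side. By Observation 2.1, the through paths keep their order. This proves that $\mathsf{new}$ and $\mathsf{drop}$ are executed correctly.

For the other instructions, join the terminals of each cluster by the vertical line segment containing them. This segment meets the drawing only at these terminals, so all other paths avoid it.

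For $\mathsf{copy}(c,c')$, the cluster and its three attached subpaths form a connected set that avoids the through paths. It lies in one region. Thus $c$ and $c'$ occupy on the right side the place that $c$ occupied on the left.

For a check, the subpath ending at the sink, the cluster, and the subpath leaving the source form another arc across the rectangle. So each checked token keeps its position. A through path above the first checked token separates its cluster from the top of the rectangle. It must therefore meet the middle line above that cluster, which it can do only at one of the $\alpha_0$ vertices of the top segment. The same argument bounds the number of paths below the last checked token, and the number between two checked tokens. Hence all requirements hold.

Conversely, fix a regular run and consider one stage. Assign the tokens not named by the instruction to vertices of the appropriate segments, in order. The segments are large enough because the run meets the requirements. Assign the named tokens to their sinks on the left and to their sources on the right.

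The left ports are now assigned to rows $a_1<\dots<a_p$ of the middle column, with $i\le a_i\le i+h-p\le i+D$. Route the $i$-th path through row $\min\{i+j,a_i\}$ of column $-D+j$, for $0\le j\le D$. For fixed $j$ these rows increase strictly with $i$, so the paths are disjoint. The right half is symmetric, where regularity ensures that the sources of a copy instruction are in the correct order. Concatenating over all stages gives the required solution. ∎

## 5 Storing bits in a list

In this section we work with one list. Fix a prime $q$, and set
$$b=q^2,\qquad \mu=q\lfloor q/2\rfloor\lfloor\log q\rfloor=\Theta(b\log b).$$

**Markers and groups.** We first create *markers* $M_1,\dots,M_b$, by executing $\mathsf{new}(M_g)$ and $\mathsf{check}(M_g;g-1,0)$ for $g=1,\dots,b$. This forces them to appear in this order. They are dropped only at the end of the program.

The *level* of any other token is the number of markers above it. So a token is above $M_g$ exactly when its level is less than $g$. Levels never change, and a copy has the level of its original.

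A *group* is a set of tokens whose multiset of levels is prescribed by the program. The list is *balanced* if each token other than a marker belongs to a group. In a balanced list, the number of tokens above and below each marker is known in advance.

To add a group to a balanced list, we insert its tokens with $\mathsf{new}$ and then check, at each of the $b$ markers, the exact numbers of tokens that should be above and below it. These checks pass exactly when the new tokens have the prescribed multiset of levels. A run may distribute those levels among the tokens in any way. A group is discarded by dropping all its tokens.

**Lemma 5.1.** *Let $c_1,\dots,c_j$ be tokens of a balanced list other than markers, with $j\le3$, and let $0\le a\le a'\le j$. With $O(1)$ instructions we can require that between $a$ and $a'$ of them are above $M_g$, leaving the list unchanged.*

**Proof.** Let $A_0$ and $A_1$ be the known numbers of tokens above and below $M_g$. Copy each $c_i$, execute $\mathsf{check}(M_g;A_0+a',A_1+j-a)$, and drop the copies. ∎

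We use two kinds of groups.

- A *Boolean* is a group $\{x,\bar x\}$ with levels $\{0,b\}$. It is true if $x$ has level $0$.
- A *register* is a group of $b$ tokens with levels $\{0,\dots,b-1\}$.

The token of a literal is above every marker if the literal is true, and below every marker otherwise. So Lemma 5.1 imposes any clause of at most three Boolean literals.

**Lemma 5.2.** *Let $c$ be a token of a register and let $S\subseteq\{0,\dots,b-1\}$. With $O(b^2)$ instructions and $O(1)$ extra tokens, we can create a Boolean $y$ that is true exactly when the level of $c$ belongs to $S$.*

**Proof.** Create $y$. For each $g=0,\dots,b-1$, create two Booleans $u$ and $v$, and proceed as follows.

If $g\ge1$, require exactly one of $c,\bar u$ to be above $M_g$. If $g=0$, require $u$ to be false. In both cases $u$ is true exactly when $c$ has level less than $g$. In the same way, use $M_{g+1}$ to make $v$ true exactly when $c$ has level less than $g+1$.

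Now $\bar u\wedge v$ says that $c$ has level $g$. Impose the clause $u\vee\bar v\vee y$ if $g\in S$, and $u\vee\bar v\vee\bar y$ otherwise. Then discard $u$ and $v$.

Whatever the level of $c$, these requirements can be met, and they force the stated value of $y$. Each value of $g$ costs $O(b)$ instructions. ∎

The tokens of a register have distinct levels, so they cannot be set independently. The next lemma shows that this costs only a constant factor in capacity.

**Lemma 5.3.** *One can define $\mu$ bits, each an explicit function of the level of one token of a register, so that every vector in $\{0,1\}^\mu$ arises from some assignment of the levels.*

**Proof.** Identify the $b$ levels with the points of the affine plane $\mathbb Z_q^2$. For each slope $a\in\mathbb Z_q$, designate $\lfloor q/2\rfloor$ *data tokens* of that slope. A data token of slope $a$ at the point $(\xi,\eta)$ stores the lowest $\lfloor\log q\rfloor$ binary digits of the residue $\eta-a\xi$. This defines $\mu$ bits.

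To obtain a given bit vector, it suffices to place each data token on a prescribed line of its slope, using distinct points. We verify Hall's condition. Take a set $X$ of data tokens whose prescribed lines include exactly $j$ distinct lines, and put $j'=\min\{j,q\}$. Each line is prescribed for at most $q/2$ tokens, and there are at most $q^2/2$ data tokens. Hence $|X|\le j'q/2$.

Two distinct lines share at most one point, so $j'$ of these lines cover at least
$$j'q-\binom{j'}2\ \ge\ \frac{j'q}{2}\ \ge\ |X|$$
points. The placement therefore exists. The remaining tokens take the unused levels. ∎

By Lemmata 5.2 and 5.3, we can *read* any of the $\mu$ bits of a register into a fresh Boolean with $O(b^2)$ instructions.

**Observation 5.4.** *The requirements in this section depend only on levels. Every choice of levels that satisfies them is realized by a regular run.*

## 6 A lower bound in terms of the width

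**Proof of Theorem 3.1.** Take the smallest prime $q$ for which $\mu\ge\nu$. By Bertrand's postulate, $b=O(\nu/\log\nu)$. Assign each clause of $\varphi$ to a bag containing all its variables. Such a bag exists because these variables form a clique of the primal graph.

The program uses one list. After creating the markers, it processes the bags in order. For each bag it does the following.

1. Create a register, and associate distinct bits of it with the variables of the bag.
2. For each variable shared with the previous bag, read its bit from both registers, impose equality by two clauses, and discard the two Booleans. Then discard the previous register.
3. Verify each clause assigned to the bag.

To verify a clause $L_1\vee\dots\vee L_r$, create a Boolean $a_0$ and require it to be false. For $i=1,\dots,r$, read the variable of $L_i$, create a Boolean $a_i$, and impose $\bar a_i\vee a_{i-1}\vee L_i$. Then discard $a_{i-1}$ and the Boolean just read. Finally, require $a_r$ to be true and discard it. These requirements can be met exactly when some $L_i$ is true.

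At the end, the program drops all remaining tokens.

The bags containing a variable are consecutive, so in any run its bit has the same value in all of them. These values satisfy $\varphi$. Conversely, a satisfying assignment gives a regular run, by Lemma 5.3 and Observation 5.4. By Lemma 4.3, the instance is monotone and is solvable exactly when $\varphi$ is satisfiable.

The program has polynomial length. At any time the list holds $b$ markers, at most two registers, and $O(1)$ further tokens. By Observation 4.2, every column has $O(b)=O(\nu/\log\nu)$ vertices. ∎

## 7 A lower bound in terms of the number of vertices

We now use many short lists, so that the expensive local steps serve all of them at once. A constraint between two lists will cost one global step, which has only a constant number of columns.

**Proof of Theorem 3.2.** After increasing $N$ by a constant factor, we may assume that clauses have at most three literals and that every variable occurs at most three times [20]. We may also assume that $N$ is large.

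Introduce one bit for each occurrence of a literal. Call two bits a *conflict* if their literals are complementary. Then $\varphi$ is satisfiable exactly when the bits can be set so that each clause contains a $1$ and no conflict consists of two $1$'s. Each bit belongs to at most two conflicts, so there are at most $3N$ conflicts.

Choose a prime $q=\Theta(N^{1/10})$. Then $b=\Theta(N^{1/5})$ and $\mu=\Theta(b\log N)$. Distribute the clauses among $B=O(N/\mu)$ lists, at most $\lfloor\mu/3\rfloor$ to each. Every list creates its markers and one register, which stores the bits of its clauses.

Each list first verifies its own clauses and its internal conflicts, by reading the bits involved and applying Lemma 5.1. This takes $O(\mu b^2)$ local steps. Here and below, a list that has nothing to do executes a vacuous check on its first marker.

The remaining conflicts form a multigraph on the lists, of maximum degree at most $2\mu$. Greedy edge coloring divides them into at most $4\mu$ *rounds*, so that each list takes part in at most one conflict per round.

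A round begins with $O(b^2)$ local steps. For every conflict of the round, the earlier of its two lists reads its bit into a Boolean $x$ and makes a copy of the token $\bar x$. The later list reads its bit into a Boolean $y$ and makes a copy of the token $y$.

**Claim 7.1.** *After these steps, one global step enforces $\bar x\vee\bar y$ and imposes no other restriction.*

**Proof.** Let $c_1$ and $c_2$ be the first markers of the earlier and the later list. Both lists are balanced apart from their one copy, and the length of every other list is known.

The copy of $\bar x$ is below $c_1$ exactly when $x$ is true. The copy of $y$ is above $c_2$ exactly when $y$ is true. Regarding $x$ and $y$ as elements of $\{0,1\}$, the numbers of tokens above $c_1$, between $c_1$ and $c_2$, and below $c_2$ are therefore
$$A_0+1-x,\qquad A_1+x+y,\qquad A_2+1-y$$
for known constants $A_0,A_1,A_2$.

The concatenation has length $p=A_0+A_1+A_2+4$. Thus $\mathsf{check}(c_1,c_2;A_0+1,A_1+1,A_2+1)$ is a valid global step. It passes exactly when $x+y\le1$. ∎

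The round executes this global step for each of its conflicts, and then drops the copies and the Booleans. After the last round, all tokens are dropped.

Every run gives a valid setting of the bits. Conversely, every valid setting gives a regular run, by Lemma 5.3, Observation 5.4, and Claim 7.1. Lemma 4.3 shows that the instance is monotone and equivalent to $\varphi$.

It remains to count vertices. All lists have length $O(b)$. There are $O(\mu b^2)$ local steps and at most $3N$ global steps. By Observation 4.2, the number of vertices is
$$O(\mu b^2\cdot Bb^2+N\cdot Bb)=O\!\left(Nb^4+\frac{N^2b}{\mu}\right)=O\!\left(N^{9/5}+\frac{N^2}{\log N}\right).\qquad∎$$

## 8 Separators adapted to a solution

In this section $G$ is connected and has $n\ge2$ vertices and $m$ edges. We set $\lambda=\lceil\log n\rceil$. The *weight* of a vertex set is the sum of its degrees. A vertex is *heavy* if its degree is at least $\lambda$. For digraphs, solutions and the sets $F$ below consist of arcs, and we keep only the shortest of any parallel arcs.

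We treat the two parts of Theorem 3.3 together. In the first part we put $\theta=1$. In the second we put $\theta=\gamma+1$ and assume for now that $\gamma\le n/\lambda$. In both cases $m=O(n)$, by (F2) and (F3).

**Definition 8.1.** A *piece* is a pair $(Y,F)$, where $F$ is a set of edges having an end in $Y$, and either

- $Y$ is a connected vertex set of weight less than $2\lambda$, or
- $Y$ consists of one heavy vertex and $|F|\le2$.

**Observation 8.2.** *There are $n^{O(1)}$ pieces, and they can be listed in polynomial time.*

Indeed, explore a connected set $Y$ by breadth-first search from one of its vertices, recording for each inspected edge whether its other end is in $Y$. The starting vertex and fewer than $2\lambda$ bits determine $Y$. A further $O(\lambda)$ bits determine $F$. Pieces of the second kind are clearly polynomial in number.

**Lemma 8.3.** *There is a bound $t=O(\sqrt{\theta n/\lambda})$ with the following property. For every solution, there are at most $t$ pieces $(Y_j,F_j)$ such that, with $X=\bigcup_jY_j$ and $F=\bigcup_jF_j$,*

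1. *every component of $G-X$ has at most $n/2$ vertices;*
2. *$F$ is the set of solution edges having an end in $X$;*
3. *deleting $X$ from the solution paths that meet $X$ leaves at most $2t$ subpaths.*

**Proof.** We partition $V(G)$ into connected *parts*. Call a solution path *long* if its weight is at least $\lambda$, and *short* otherwise. Short paths contain no heavy vertex.

Every heavy vertex forms its own part. Delete the heavy vertices from the long paths. Cut each remaining subpath greedily into subpaths of weight in $[\lambda,2\lambda)$, followed by at most one lighter subpath. Each of these is a part. We call the parts lying on long paths *fragments*.

The vertices not yet assigned are covered by the short paths and by the unused vertices that are not heavy. Start with each short path and each such vertex as a separate part. Among these parts, repeatedly merge two adjacent ones as long as both have weight less than $\lambda$. The resulting parts have weight less than $2\lambda$, and each of them contains every solution path that it meets.

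Let $Q$ be the minor of $G$ obtained by contracting all parts.

**Claim 8.4.** *The treewidth of $Q$ is $O(\sqrt{\theta n/\lambda})$.*

**Proof.** At most $2m/\lambda$ parts have weight at least $\lambda$. The number of lighter fragments is at most the number of heavy vertices plus the number of long paths, hence at most $4m/\lambda$. The remaining parts are pairwise non-adjacent, because the merging has stopped. So $Q$ has a vertex cover $C$ of size $\tau=O(n/\lambda)$.

An $r\times r$ grid has a matching of size $\lfloor r^2/2\rfloor$, and taking minors does not increase the vertex cover number. Hence every grid minor of $Q$ has side $O(\sqrt\tau)$. In a proper minor-closed class, the claim follows from (F2).

For Euler genus at most $\gamma$, let $s$ be the number of vertices outside $C$ of degree at least three. The bipartite bound in (F3) gives $3s\le2(\tau+s)+2\gamma$, so $s=O(n/\lambda)$. Delete the vertices outside $C$ of degree at most one, and dissolve those of degree two. The resulting graph has $O(n/\lambda)$ vertices and Euler genus at most $\gamma$, so (F3) bounds its treewidth as required. Restoring the removed vertices gives treewidth at most the maximum of this bound and two. ∎

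Apply (F1) to $Q$, weighting each part by its number of vertices. We obtain at most $t=O(\sqrt{\theta n/\lambda})$ parts $Y_j$ whose union satisfies (1). Let $F_j$ consist of the solution edges having an end in $Y_j$. Then $(Y_j,F_j)$ is a piece, and (2) holds.

A short path that meets $X$ lies entirely in $X$. A long path that meets $X$ does so in some number $i\ge1$ of fragments, and leaves at most $i+1\le2i$ subpaths. Summing over the long paths gives (3). ∎

**Algorithm 1.** *Input:* an instance of min-sum Disjoint Paths. *Output:* an optimal solution, or a report that none exists.

1. Reject if two different pairs share a terminal or if some pair lies in two different components. Treat the components separately, and solve those of constant size by brute force.
2. Enumerate all choices of at most $t$ pieces $(Y_j,F_j)$ and at most $2t$ *new pairs* of vertices outside $X=\bigcup_jY_j$. Keep those for which every component of $G-X$ has at most $n/2$ vertices. For each such choice:
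   - Form an instance on $G-X$. Its pairs are the new pairs, together with the original pairs that have no terminal in $X$ or in a new pair.
   - Solve this instance recursively.
   - If the returned paths together with $\bigcup_jF_j$ form a solution of the original instance, record it.
3. Return the shortest recorded solution, if there is one.

**Proof of Theorem 3.3.** The algorithm records only valid solutions. Suppose that a solution exists, and apply Lemma 8.3 to an optimal one. As new pairs, take the first and last vertices of the subpaths in (3).

The algorithm considers this choice. Each original pair whose path meets $X$ has its source in $X$ or in a new pair, and the other original pairs have no such terminal. So the recursive instance asks precisely for replacements of the portions of the optimal solution outside $X$. By induction it returns disjoint paths with the same ends and no greater total length. Adding the edges of $F$ joins them into a solution of the original instance, which is therefore optimal.

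By Observation 8.2, the number of choices in Step 2 is
$$n^{O(t)}=2^{O(\sqrt{\theta n\log n})}.$$
Each choice leads to at most $n$ connected subinstances with at most $n/2$ vertices each. The running time thus satisfies
$$T(n)\le2^{O(\sqrt{\theta n\log n})}\cdot\bigl(n\,T(n/2)+n^{O(1)}\bigr).$$
The exponents decrease geometrically along the recursion, so $T(n)=2^{O(\sqrt{\theta n\log n})}$. Enumerating the choices one at a time uses polynomial space. This proves the first part.

For the second part, it remains to treat calls in which $\gamma>n/\lambda$. For every pair $(s_i,t_i)$ and every $U\subseteq V(G)$, compute a shortest $s_i$–$t_i$ path in $G[U]$. Combine these paths by dynamic programming over $i$ and the set of vertices allotted to the first $i$ pairs. This takes $3^n\cdot n^{O(1)}$ steps. Since $n\le\sqrt{\gamma n\lambda}$, it is within the claimed bound. ∎

## 9 Conclusions and open problems

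On a fixed surface, the connectivity patterns across a suitable separator are single-exponential in number [18]. For Disjoint Paths, the names of the crossing paths carry an additional logarithmic factor of information. Theorem 3.1 shows that an instance can make full use of it, so Scheffler's dependence on the width is optimal on every surface unless $\mathsf{FPT}=\mathsf{W}[1]$.

In terms of the number of vertices, only the square root of this factor survives. A separator pays $\log n$ bits to cross a long path, but can then follow it for a while at no greater cost. Theorems 3.2 and 3.3 identify $\sqrt{n\log n}$ as the right exponent relative to 3-SAT. If 3-SAT does have subexponential algorithms, Theorem 3.2 remains a limit on how far planar Disjoint Paths can be improved without further progress on 3-SAT. It would then be interesting to know whether such algorithms can speed up Algorithm 1.

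We have not shown that the dependence on $\gamma$ in Theorem 3.3 is optimal. We also leave open the best constant $c$ for which planar Disjoint Paths can be solved in $w^{cw}\cdot n^{O(1)}$ steps on graphs of pathwidth $w$.
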